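\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,euscript}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\scrC}{\EuScript{C}}
\newcommand{\scrD}{\EuScript{D}}
\newcommand{\scrH}{\EuScript{H}}
\newcommand{\scrL}{\EuScript{L}}
\newcommand{\scrO}{\EuScript{O}}
\newcommand{\scrQ}{\EuScript{Q}}
\newcommand{\scrW}{\EuScript{W}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tor}{\mathrm{t}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
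\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Multi-bubble plumbings: integral mirrors and exact Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the plumbings of chains of lens spaces along circles, which include the double bubbles $W_k$ of Smith and Wemyss. Over any commutative ring, we identify their wrapped Fukaya categories with relative singularity categories of $cA_n$ resolutions. We then classify their closed exact Lagrangians, with no assumption on the Maslov class or on orientability: each is diffeomorphic, and over any field quasi-isomorphic, to a matching cycle. In particular, a closed connected exact Lagrangian in $W_k$ is diffeomorphic to $S^3$ or $L(k,1)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
The double bubble $W_k$ is the plumbing of two copies of $T^*S^3$ along an unknot, framed so that surgery on the two cores gives $L(k,1)$. Here $L(1,1)=S^3$ and $L(0,1)=S^1\times S^2$. Smith and Wemyss \cite{SW} matched the category generated by the cores with sheaves on a pair of flopping curves, working over $\bC$, or in characteristic $k$ when $k$ is an odd prime. For $k=1$ and for odd primes, they used this to classify the closed exact Lagrangians of Maslov class zero up to quasi-isomorphism. Asplund and Li \cite{AL} extended the mirror theorem to all $k\geq1$ and all fields, and Xie and Li \cite{XL} extended it to many longer chains.

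Two topological questions were left open. The first is whether $W_k$ contains an exact Lagrangian with non-zero Maslov class \cite[Remark 1.9]{SW}. The second is which diffeomorphism types occur. By \cite[Lemma 1.8]{AL}, for $k\geq1$ the prime summands of an orientable exact Lagrangian are copies of $S^1\times S^2$, certain lens spaces and certain prism manifolds. It is suggested in \cite[Remark 1.9]{AL} that the prime examples should be just $S^3$ and $L(k,1)$.

This paper proves the mirror theorem over the integers and settles both questions, for chains of any length.

\subsection{Constructions}
Fix $n\geq1$ and primitive classes $v_0,\dots,v_n\in H_1(T)=\bZ^2$, where $T$ is the two-torus. On the A-side, $W=W(v_0,\dots,v_n)$ is the total space of the Morse--Bott--Lefschetz fibration over $\bC$ with fibre $T^*T$ and vanishing cycles $v_i$. An embedded path joining the $i$th and $j$th critical values, and avoiding the others, carries a closed exact Lagrangian called a \emph{matching cycle}. We write $L_{ij}$ for the standard one. It is $S^1\times S^2$ if $v_i=\pm v_j$, and otherwise a lens space with fundamental group of order $|\det(v_i,v_j)|$.

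The manifold $W$ is the plumbing along circles of the cotangent bundles of the \emph{cores} $Q_j=L_{j-1,j}$. Such spaces are called multi-bubble plumbings in \cite{KSW,XL}. For a basis $a,b$ of $\bZ^2$ we have $W_k=W(a,b,a+kb)$ by \cite[Example 4.2]{SW}.

On the B-side, fix a commutative ring $\Bbbk$ and units $q_0,\dots,q_n\in\Bbbk^\times$, and put
\[
R=\Bbbk[s_1^{\pm1},s_2^{\pm1}],\qquad f_i=1-q_is^{v_i}.
\]
The ordered factors $f_i$ determine a crepant resolution
\[
Y\to\Spec R[u,v]/(uv-f_0\cdots f_n),
\]
which is smooth over $\Bbbk$. The $q_i$ also determine a $B$-field on $W$, and we write $\scrW_q(W;\Bbbk)$ for the wrapped Fukaya category twisted by it. The setting of \cite{SW} is $q=1$.

\subsection{Categorical results}
A superscript $\pi$ denotes idempotent completion.

\begin{Theorem}[\S\ref{sec:mirror proof}]\label{thm:mirror}
For all $\Bbbk$, $v_i$ and $q_i$, there is an equivalence
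\[
\rD^\pi\scrW_q(W;\Bbbk)\simeq\bigl(\Perf(Y)/\langle\scrO_Y\rangle\bigr)^\pi.
\]
\end{Theorem}

The corresponding result of \cite{XL} is over a field, and assumes that each $v_i$ has a coordinate $\pm1$ and that $v_0\neq\pm v_n$. The shape of the answer was predicted by Lekili and Segal \cite{LS}; see also \cite{EL}. Our proof is by sectorial descent \cite{GPS}, which was applied to a single lens space in \cite{KL}.

Let $\scrQ_k$ be the category split-generated by the cores of $W_k$. Let $\scrC_m$ be the category of \cite{SW} generated by the two flopping curves over $uv=xy(x^m+y)$, or over $uv=xy^2$ when $m=0$. The following contains \cite[Theorem 1.1]{SW}.

\begin{Corollary}[\S\ref{sec:mirror proof}]\label{cor:cores}
Let $k\geq0$.
\begin{enumerate}
\item Over $\bZ$, we have $\scrQ_k\simeq\langle\scrO_{C_1}(-1),\scrO_{C_2}(-1)\rangle\subset\Perf(Y)$, where $C_1$ and $C_2$ are the exceptional curves over $s=(1,1)$.
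\item Over any field $\bK$, we have $\scrQ_0\simeq\scrC_0$, and $\scrQ_k\simeq\scrC_m$ for $k\geq1$. Here $m$ is the largest power of $\operatorname{char}\bK$ dividing $k$, with $m=1$ in characteristic zero.
\end{enumerate}
\end{Corollary}

\subsection{Topological results}
Our main result is the following.

\begin{Theorem}[\ref{cor:graded}, \ref{thm:maslov}, \ref{thm:diffeo}]\label{thm:main}
Let $L\subset W(v_0,\dots,v_n)$ be any closed connected exact Lagrangian submanifold.
\begin{enumerate}
\item $L$ is orientable and its Maslov class vanishes.
\item There are $i<j$ such that $[L]=\pm[L_{ij}]$ in $H_3(W;\bZ)$ and $L$ is diffeomorphic to $L_{ij}$.
\item Over any field and for any $q$, every rank one brane on $L$ is quasi-isomorphic to a rank one brane on a matching cycle.
\end{enumerate}
\end{Theorem}

The pure braid group acts transitively on paths with given endpoints, so this specialises as follows.

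\begin{Corollary}
Let $k\geq0$, and let $L\subset W_k$ be a closed connected exact Lagrangian. Then $L$ has Maslov class zero. Either $L\cong S^3$ and $\pm[L]\in\{[Q_1],[Q_2]\}$, or $L\cong L(k,1)$ and $\pm[L]=[Q_1]+[Q_2]$. Over any field, each rank one brane on $L$ is quasi-isomorphic to a brane on a pure braid image of a core or of the surgery.
\end{Corollary}

For $n=1$, $W$ is a cotangent bundle, and Theorem~\ref{thm:main} recovers cases of the theorems of Abouzaid and Kragh \cite{Kr,AK}.

The proof has three steps. Graded objects are classified in \S\ref{sec:graded}, using the tilting method of \cite[\S6]{SW} in the form given to it by Hara and Wemyss \cite{HW}.

A Lagrangian with non-zero Maslov class defines only periodic objects, where that method does not apply. In \S\ref{sec:maslov} we show that a periodic object reduces, over a point of $\Spec R$, to a tame matrix problem, whose indecomposables have at most one parameter. On the other hand, a three-manifold with $b_1>0$ carries two-parameter families of local systems of complexes. Comparing the two forces the Maslov class to vanish.

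Finally, \S\ref{sec:torsion} identifies the lens space by its Reidemeister torsion. Torsion was used for this purpose in \cite{AK} and by Kim \cite{Kim}, with coefficients coming from the ambient fundamental group. As $W_k$ is simply connected, we use the monodromy of a generic $B$-field instead. The idea of constraining exact Lagrangians by generic twisting goes back to Ritter \cite{Ri}.

\subsection{Future work}
We do not prove that $L$ is Hamiltonian isotopic to a matching cycle. That statement contains the nearby Lagrangian conjecture for $T^*S^3$. Also, our proof of Theorem~\ref{thm:main}(3) allows the matching path to depend on the coefficients, although its endpoints do not.

\subsection*{Conventions}
Closed Lagrangians are embedded and connected, and $S^3$ counts as a lens space. Triangulated categories are taken with their dg enhancements. Standard consequences of geometrisation can be found in \cite{AFW}.

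\section{Plumbings and filtered complexes}

\subsection{Plumbings}
Let $H_i$ be the solid torus with boundary $T$ and meridian $v_i$. Let $P$ be the Liouville sector given by a closed disc with $n+1$ boundary points removed. Number its sides $0,\dots,n$ cyclically, and call the puncture between sides $j-1$ and $j$ the corner $j\in\bZ/(n+1)$.

Cutting the base of the fibration into $n+1$ half-planes, each containing one critical value, and a central polygon gives the \emph{presentation}
\[
W=(P\times T^*T)\ \cup\ T^*H_0\cup\dots\cup T^*H_n,
\]
with $T^*H_i$ glued along side $i$. This may be taken as the definition of the Weinstein manifold $W$. For $1\leq j\leq n$, let $D_j$ be the product of an arc from corner $0$ to corner $j$ with a cotangent fibre of $T$. It meets $Q_j$ once and misses the other cores.

The space $W$ retracts to the union of the $H_i$ along $T$. Orient the $H_i$ so that they induce the same orientation on $T$. Then
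\[
H_3(W;\bZ)=\Bigl\{\textstyle\sum m_i[H_i]\ \Big|\ \sum m_i=0\Bigr\},\qquad [L_{ij}]=[H_i]-[H_j],
\]
so matching cycles have primitive classes. The meridian discs form a basis of $H_2(W,T)$, and we write $\beta_i\in H^2(W,T)$ for the dual basis. Since $T$ bounds, the $\beta_i$ generate $H^2(W;\bZ/2)$.

\subsection{Coefficients}
The cotangent fibres, together with a line field on $P$ tangent to its sides, give an orientable Lagrangian polarisation of $W$. We use the grading and orientation data which it determines \cite[\S5]{GPS2}. This is the sign convention in which $HF^*(Q_j,Q_{j+1})$ is a shift of $H^*(S^1)$, as in \cite{SW}. The grading is the only one unless all the $v_i$ are parallel. The Maslov class $\mu\in H^1(L;\bZ)$ of a Lagrangian reduces modulo two to $w_1(L)$.

Represent $\beta_i$ by a cocycle supported in $T^*H_i$. In $\scrW_q$, a holomorphic curve $u$ has the extra weight $\prod q_i^{\beta_i(u)}$. A \emph{brane} is a graded Lagrangian with a local system twisted by this cocycle and by the orientation data. For a closed exact $L$,
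\begin{equation}\label{eqn:HF}
HF^*((L,\xi),(L,\xi'))=H^*(L;\Hom(\xi,\xi')).
\end{equation}
Taking $q_i=\pm1$ amounts to changing the background class, so some choice of signs makes the background class zero. We call this choice \emph{untwisted}.

The Floer-theoretic results quoted below are stated in the literature for such sign twistings. A general $q$ changes only the weights of curves, and the proofs are the same. Parts (1) and (2) of Theorem~\ref{thm:main} use a general $q$ only in \S\ref{sec:torsion}.

\subsection{The wrapped category}
Let $\scrD$ be the derived category of all modules over $\scrW_q(W;\Bbbk)$.

\begin{Proposition}\label{prop:model}
$\scrD$ is equivalent to the category whose objects consist of
\begin{enumerate}
\item a sequence $0=F_0\to F_1\to\dots\to F_n\to F_{n+1}=0$ in $\rD(R)$;
\item for $0\leq i\leq n$, an object $V_i\in\rD(R/f_i)$ and an isomorphism $\Cone(F_i\to F_{i+1})\cong V_i$ in $\rD(R)$.
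\end{enumerate}
The complex $F_j$ is the value of the module on $D_j$.
\end{Proposition}

\begin{proof}
We use three standard results.
\begin{enumerate}
\item[(a)] Gluing Weinstein sectors along Weinstein boundaries gives a homotopy pushout of wrapped categories, hence a fibre product of module categories \cite[Theorems 1.28 and 1.35]{GPS}.
\item[(b)] The K\"unneth functor for Weinstein sectors is a Morita equivalence \cite[Theorems 1.5 and 1.13]{GPS}.
\item[(c)] For a compact manifold $M$, modules over $\scrW(T^*M)$ are local systems of complexes on $M$, compatibly with restriction to $\partial M$. They are twisted by the difference between the chosen coefficient data and that of the cotangent polarisation \cite{Ab,GPS,GPS2}.
\end{enumerate}
By (c), $T^*T$ contributes $\rD(R)$. A twisted local system on $H_i$ is a module over $R/f_i$, and restriction to $T$ is the forgetful functor.

The category $\scrW(P)$ is that of the $A_n$ quiver, generated by the arcs from corner $0$. The arc parallel to side $i$ is the cone between the $i$th and $(i+1)$st of these. So by (b), modules for $P\times T^*T$ are the sequences in (1), and restriction to side $i$ takes the $i$th cone. Now apply (a).
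\end{proof}

In particular $\scrD$ is $R$-linear. Over a field $\bK$, call an object $N$ \emph{finite} if $\bigoplus_j F_j$ has finite-dimensional cohomology. A finite object splits according to its \emph{support}, a finite subset of $\Spec R$. It has a class
\[
[N]=\sum\chi(F_j)[Q_j]\in H_3(W;\bZ).
\]
A closed brane $(L,\xi)$ is finite. Its class is $\operatorname{rk}(\xi)[L]$, since $\chi(F_j)$ is $\operatorname{rk}(\xi)$ times an intersection number with $D_j$.

A rank one brane on $Q_j$ is the same as a point $s$ with $f_{j-1}(s)=f_j(s)=0$, namely its holonomy along $T$. With its standard grading it has $F_j=\Bbbk$, on which $R$ acts through $s$, and $F_l=0$ for $l\neq j$.

\subsection{Half twists}

\begin{Lemma}\label{lem:half}
Let $n\geq2$ and $1\leq i\leq n$. Then $W$ has a second presentation, with $(v_{i-1},q_{i-1})$ and $(v_i,q_i)$ exchanged, in which $F'_j=F_j$ as complexes of $R$-modules for $j\neq i$, and $Q_i'=Q_i[1]$.
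\end{Lemma}

\begin{proof}
Cut $P$ along an arc from corner $i-1$ to corner $i+1$, leaving the $D_j$ with $j\neq i$ outside the piece that is cut off. This piece is $T^*Q_i$, stopped along one of the two unit conormal tori of the Heegaard surface $T\subset Q_i$. The other conormal torus gives the sector with $v_{i-1}$ and $v_i$ in the opposite order.

Move the front $T$ into one of the two solid tori until it collapses onto the core circle, and continue until it has returned to $T$. Its co-orientation is then reversed. This is a Legendrian isotopy, so it deforms one presentation into the other. It does not change the outside piece, the Lagrangian $Q_i$, or the classes of the $H_l$ and of their meridian discs.

The front passes once through a caustic of corank one. Hence the grading of $Q_i$ relative to the outside changes by $\pm1$, with opposite signs for the two solid tori. Choose the one which gives $[1]$.
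\end{proof}

In the fibration, this deformation exchanges two critical values by a half twist. So the cores of any presentation reached by repeating it are matching cycles. Supports are the same in both presentations, since $R$ acts in the same way on the $F_j$ with $j\neq i$ and on branes on $Q_i$.

\section{Mirrors from flops}

\subsection{The resolution}
Consider the quiver with vertices $\bZ/(n+1)$ and arrows $a_i\colon i\to i+1$ and $b_i\colon i+1\to i$ for $0\leq i\leq n$. Let $\Lambda$ be its path algebra over $R$, modulo the relations that $a_ib_i$ and $b_ia_i$ are $f_i$ times the relevant idempotents. Exchanging $a_i$ and $b_i$ identifies $\Lambda$ with its opposite.

Let $Y$ be the moduli space of representations which have rank one at each vertex and are generated from vertex $0$. It is covered by the charts
\[
U_i=\{a_0\cdots a_{i-1}\neq0,\ b_{i+1}\cdots b_n\neq0\}\cong\Spec R[a_i,b_i]/(a_ib_i-f_i),
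\]
which are smooth over $\Bbbk$ because $v_i$ is primitive. The functions $u=\prod a_i$ and $v=\prod b_i$ give the map to $uv=f_0\cdots f_n$. Write $\scrL_0=\scrO_Y,\scrL_1,\dots,\scrL_n$ for the tautological line bundles.

Over a field the next lemma is well known \cite{VdB,IW,EL}. We include a proof which works over $\Bbbk$.

\begin{Lemma}\label{lem:tilting}
$\bigoplus\scrL_j$ is a tilting bundle with endomorphism algebra $\Lambda$.
\end{Lemma}

\begin{proof}
We have $U_i\cap U_l\subset U_j$ for $i<j<l$. So cohomology is computed by the two-term complex
\[
\textstyle\bigoplus\Gamma(U_i)\to\bigoplus\Gamma(U_i\cap U_{i+1}).
\]
Grade it by $\bZ^{n+1}$, giving $a_i$ and $b_i$ the degrees $\pm e_i$. The weights $m$ occurring for $\scrL_j^{-1}\otimes\scrL_l$ are the net edge-crossings of paths from $j$ to $l$. Their entries differ by at most one, so they are all $\geq0$ or all $\leq0$.

In the first case, the weight $m$ parts on $U_i$ and on $U_i\cap U_{i+1}$ are both freely generated over $R$ by $\prod_{h\leq i}a_h^{m_h}\prod_{h>i}b_h^{-m_h}$. Hence $H^1=0$ in this weight, and $H^0$ is freely generated by $\prod a_h^{m_h}$. The second case is symmetric. Thus there are no higher Ext groups. The non-backtracking paths, which span $\Lambda$, map to a basis of the endomorphism algebra.

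For $1\leq i\leq j\leq n$, the sections $a_0\cdots a_{i-1}$ of $\scrL_i$ and $b_j\cdots b_n$ of $\scrL_j$ have no common zero. So there is an exact sequence
\[
0\to\scrO_Y\to\scrL_i\oplus\scrL_j\to\scrL_i\otimes\scrL_j\to0.
\]
By induction on degree, all monomials in the $\scrL_j$ lie in the thick subcategory generated by the bundle. Each affine chart $U_i$ is the non-vanishing locus of a section of $\bigotimes\scrL_j$, so this line bundle is ample and its powers generate.
\end{proof}

\subsection{Matching the A- and B-sides}\label{sec:mirror proof}

\begin{Proposition}\label{prop:Lambda}
There is an $R$-linear equivalence between $\scrD$ and the subcategory of $\rD(\Lambda)$ of complexes which are acyclic at vertex $0$. It identifies $F_j$ with the component at vertex $j$.
\end{Proposition}

\begin{proof}
Let $\Gamma_i$ be the $R$-algebra on the two vertices $i,i+1$, with the arrows $a_i,b_i$ and their relations. Given a dg module $F\rightleftarrows F'$, the map $b_i$ defines an operator $\epsilon$ on $\Cone(a_i)$ with $\epsilon^2=0$ and $[d,\epsilon]=f_i$. This makes the cone a module over the Koszul resolution of $R/f_i$.

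We obtain a functor from $\rD(\Gamma_i)$ to the category of $R$-linear maps $F'\to V$ with $V\in\rD(R/f_i)$. It commutes with the functors $F'$ and $F=\operatorname{fib}(F'\to V)$. In the target, these two functors are corepresented by the compact generators $(R\to R/f_i)$ and $(R\to0)$, which are the images of the two projective $\Gamma_i$-modules. So the functor is an equivalence.

The algebra $\Lambda$ is obtained by gluing the $\Gamma_i$ at their vertices. Each $\Gamma_i$ is free over $R$ on its idempotents and its two arrows, so this gluing is a homotopy colimit of $R$-linear categories. An object of $\rD(\Lambda)$ is therefore a cyclic sequence $F_0\to\dots\to F_n\to F_0$ with an $R/f_i$-structure on the $i$th cone. Setting $F_0=0$ gives the category of Proposition~\ref{prop:model}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
By Lemma~\ref{lem:tilting} and Proposition~\ref{prop:Lambda}, $\scrD$ is the right orthogonal of $\scrO_Y$ in $\rD_{\mathrm{qc}}(Y)$. Its compact objects form $(\Perf(Y)/\langle\scrO_Y\rangle)^\pi$ by \cite{Ne}.
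\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cores}]
We have $\scrL_l\cdot C_j=\delta_{jl}$. So $\scrO_{C_j}(-1)[1]$ corresponds to the module of rank one at vertex $j$ on which $s_1=s_2=1$. This module is $Q_j$, which gives (1).

Over a field, the category in (1) depends only on the completion of $R$ at $(1,1)$ and on the $f_i$ up to units. For $k\geq1$, take the formal coordinates $y=1-s_1$ and $x=s_2^{-k/m}-1$. Then $f_0=y$, the factor $f_1$ is a unit multiple of $x$, and $f_2=s_2^k(x^m+y)$. For $k=0$ the factors are $y,x,y$. These are the ordered factors defining the resolutions of \cite[Lemma 3.1]{SW}.
\end{proof}

\section{Classification of graded objects}\label{sec:graded}

We now work over a field $\bK$. Proposition~\ref{prop:Lambda} gives each presentation a t-structure on $\scrD$, with cohomology functors $\rH^*$.

Call $i$ \emph{visible} at $s\in\Spec R(\bK)$ if $f_i(s)=0$. On a simple module supported at $s$, the arrows $a_i,b_i$ are invertible if $i$ is not visible. They vanish if $i$ is visible, since $F_0=0$ and $a_ib_i=b_ia_i=0$ make them generate a nilpotent ideal. So there is one simple module for each pair $i<j$ of consecutive visible indices. It has $F_l=\bK$ for $i<l\leq j$ and zero otherwise, and its class is $[L_{ij}]$.

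\begin{Theorem}\label{thm:bricks}
Let $N\in\scrD$ be finite, with $\Hom(N,N[r])=0$ for $r<0$ and $\End(N)=\bK$. Then $N$ is a rank one brane on a matching cycle. If its support carries only one simple module, then $N$ is a shift of that module.
\end{Theorem}

\begin{proof}
Since $R$ acts through $\End(N)=\bK$, the support is a single point $s\in\Spec R(\bK)$. We work with finite objects supported there.

Shift $N$ so that its lowest and highest cohomology lie in degrees $0$ and $t$. Choose a simple submodule $S\subset\rH^0(N)$. If $\Hom(N,S[-t])\neq0$, then the composite $N\to S[-t]\to N[-t]$ is non-zero on $\rH^t$. So $t=0$, the composite is invertible, and $N\cong S$. This proves the last statement.

In general, first use Lemma~\ref{lem:half} to move the visible indices to the start. The simple modules are then branes $S_i$ on cores $Q_i$. We argue by induction on $t$. By the previous paragraph, we may assume that $S=S_i$ satisfies $\Hom(N,S_i[-t])=0$.

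An object $X$ lies in $\scrD^{\leq0}$ if and only if $F_j(X)$ has no positive cohomology for $j\neq i$, and $\Hom(X,S_i[r])=0$ for $r<0$. Indeed, under the first condition, a top cohomology module in positive degree would surject onto $S_i$. Comparing with the presentation of Lemma~\ref{lem:half}, where $S_i'=S_i[1]$, gives
\begin{equation}\label{eqn:tilt}
\scrD'^{\leq0}=\{X\in\scrD^{\leq0}\mid\Hom(X,S_i)=0\}.
\end{equation}
Hence $N\in\scrD'^{\leq t}$. Also $N\in\scrD^{\geq0}\subset\scrD'^{\geq0}$. If the range of degrees has shrunk, we apply the inductive hypothesis. Otherwise we repeat the step in the new presentation. It remains to show that this cannot continue for ever.

Let $\scrH_r$ and $\scrD_r^{\leq0}$ be the heart and aisle after $r$ steps. We claim that $\scrD_0^{\leq-1}\subset\scrD_r^{\leq0}\subset\scrD_0^{\leq0}$, and that the simple object $S$ chosen in $\scrH_r$ lies in $\scrH_0$.

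The inclusions say that $\scrH_r$ is a tilt of $\scrH_0$, so $S$ lies in $\scrH_0$ or in $\scrH_0[1]$. It has a non-zero map to $N\in\scrD_0^{\geq0}$, so it lies in $\scrH_0$. Then $\Hom(\scrD_0^{\leq-1},S)=0$, and \eqref{eqn:tilt} gives the inclusions for $r+1$. This proves the claim.

Let $\sigma$ be the permutation describing the order of the solid tori after $r$ steps. Then $[S]=[H_{\sigma(i-1)}]-[H_{\sigma(i)}]$ for some $i$. As $S\in\scrH_0$, this is a non-negative combination of the original classes $[Q_j]$, so $\sigma(i-1)<\sigma(i)$. Each step therefore adds an inversion to $\sigma$, and there are at most $\binom{n+1}{2}$ steps.
\end{proof}

\begin{Corollary}\label{cor:graded}
Let $L\subset W$ be a closed exact Lagrangian with $\mu=0$. Then Theorem~\ref{thm:main}(3) holds for $L$, and $[L]=\pm[L_{ij}]$ for some $i<j$. Either $L$ and $L_{ij}$ are both lens spaces, or they are both $S^1\times S^2$.
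\end{Corollary}

\begin{proof}
The first claim follows from \eqref{eqn:HF} and Theorem~\ref{thm:bricks}.

Now use untwisted coefficients over $\bC$. As $L$ is orientable, it is spin. An irreducible representation of $\pi_1L$ of finite rank $r$ then gives an object satisfying the hypotheses of Theorem~\ref{thm:bricks}. So $r[L]=\pm[L_{ij}]$ for some $i<j$, and primitivity gives $r=1$. Taking the trivial representation also gives $H^*(L;\bC)\cong H^*(L_{ij};\bC)$.

Thus every finite quotient of $\pi_1L$ is abelian. Three-manifold groups are residually finite, so $\pi_1L$ is abelian. Hence $L$ is a lens space, $S^1\times S^2$ or $T^3$, and its cohomology gives the last claim.
\end{proof}

\section{Periodic objects and the Maslov class}\label{sec:maslov}

In this section the coefficients are untwisted, so all our categories are defined over $\bQ$. A \emph{periodic} object is a $\bZ/2$-graded one over $\bC$, that is, an object after extending scalars to Laurent polynomials in a variable of degree two. A field automorphism $\tau$ of $\bC$ acts on such objects, and we write $N\mapsto{}^\tau\!N$.

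\subsection{Tameness}
We use the classification of representations of bunches of chains, due to Nazarova and Roiter \cite{NR} and Bondarenko \cite{Bo}. It also underlies the description by curves of objects in Fukaya categories of surfaces \cite[\S4]{HKK}. We need the following case.

Take finitely many invertible complex matrices. In each, divide the rows into totally ordered stripes, and likewise the columns. Match some of the stripes in pairs of equal size. The allowed moves are:
\begin{itemize}
\item a change of basis in an unmatched stripe;
\item the same change of basis in two matched stripes;
\item adding a multiple of a row or column to one in a later stripe of the same matrix.
\end{itemize}
The theorem states that these moves reduce the matrices to a direct sum of \emph{strings} and \emph{bands}. All entries of such a summand are $0$ or $1$, apart from the eigenvalue $\lambda$ of one Jordan block in a band.

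For $s\in\Spec R(\bC)$, let $\scrD_s$ be the base change of $\scrD$ along $s\colon R\to\bC$. It is described as in Proposition~\ref{prop:model}, with $R$ replaced by $\bC$. The ring $R/f_i$ is replaced by the exterior algebra $\bC[\epsilon]$ if $i$ is visible, and by $0$ if not. So $\scrD_s$ is defined over $\bQ$.

\begin{Lemma}\label{lem:tame}
A non-zero finite periodic object of $\scrD_s$ has a non-zero direct summand which is defined over $\bQ(\lambda)$ for some $\lambda\in\bC$.
\end{Lemma}

\begin{proof}
The object consists of a sequence $F$, modules $V_i$, and isomorphisms $\phi_i^\pm$ from the even and odd cohomology of the $i$th cone of $F$ to that of $V_i$.

The sequence $F$ is a sum of shifts of the intervals $E_{ij}$, $i<j$, which are $\bC$ in the positions $i<l\leq j$. The interval $E_{ij}$ contributes one basis vector to the $i$th cone and one to the $j$th. Up to shift there are morphisms
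\[
E_{i-1,i}\to\dots\to E_{0,i}\to E_{i,n}\to\dots\to E_{i,i+1},
\]
given by inclusions, a connecting map and projections. Every composite of these is an isomorphism on the $i$th cone and zero on the others. This divides the columns of the $\phi_i^\pm$ into ordered stripes, matched in pairs.

A minimal $A_\infty$-model for $V_i$ is an odd square-zero operator $\partial$ on $\rH^*(V_i)[[w]]$ which is divisible by $w$. Morphisms are $\bC[[w]]$-linear chain maps, and they act on cohomology by reduction modulo $w$. By Smith normal form, $V_i$ is a sum of pieces $\partial x_m=w^my_m$ with $m\geq1$, and pieces $\partial z=0$. Order the types of generator by
\[
x_1<x_2<\dots<z<\dots<y_2<y_1.
\]
For $e<e'$ there is a chain map between suitable shifts of their pieces which, modulo $w$, sends $e$ to $e'$ and kills any other generator. For $x_m\mapsto x_{m'}$ take $y_m\mapsto w^{m'-m}y_{m'}$. For $y_m\mapsto y_{m'}$ take $x_m\mapsto w^{m-m'}x_{m'}$. In the remaining cases send the other generator to zero. This divides the rows into ordered stripes, with $x_m$ matched to $y_m$.

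Every allowed move is thus induced by an automorphism of $F$ or of some $V_i$, and does not change the object. A string or band summand of the matrices gives the required summand.
\end{proof}

\subsection{Local systems}
Let $L\subset W$ be closed and exact, with arbitrary Maslov class. Let $\Loc(L)$ be the category of modules over $\scrW(T^*L)$, formed with the grading and orientation data of $W$. By (c) above, its objects are twisted local systems of complexes on $L$.

Sylvan \cite[Theorem 1.8]{Sy} proved that Viterbo restriction from a Weinstein manifold to a Liouville subdomain which is itself Weinstein is a homological epimorphism. Equivalently, pullback of modules is fully faithful. Applied to a neighbourhood of $L$, this gives a fully faithful functor
\[
\iota\colon\Loc(L)\hookrightarrow\scrD.
\]
Homological epimorphisms persist under extension of scalars, so $\iota$ is also fully faithful on periodic objects. Viterbo restriction takes each $D_j$ to a perfect complex, so $\iota E$ is finite when $E$ has finite-dimensional stalk cohomology.

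\begin{Proposition}\label{prop:one parameter}
Let $E$ be a periodic object of $\Loc(L)$ with finite-dimensional stalk cohomology, and let $s$ lie in the support of $\iota E$. There is $\lambda\in\bC$ with the following property. If $\tau$ fixes $\bQ(s,\lambda)$, then the thick subcategories generated by $E$ and by ${}^\tau\!E$ have a non-zero object in common.
\end{Proposition}

\begin{proof}
The image of $\iota E$ in $\scrD_s$ is non-zero and finite. Let $X$ be the summand given by Lemma~\ref{lem:tame}, regarded as an object of $\scrD$. It is a non-zero summand of $\iota E\otimes_R^{\mathbf L}\bC_s$. The residue field $\bC_s$ is perfect over $R$, so $X$ lies in the thick subcategory generated by $\iota E$. If $\tau$ fixes $\bQ(s,\lambda)$, then $X\cong{}^\tau\!X$ also lies in the one generated by $\iota({}^\tau\!E)$. Now use full faithfulness.
\end{proof}

\subsection{Vanishing of the Maslov class}

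\begin{Theorem}\label{thm:maslov}
Every closed exact Lagrangian $L\subset W$ has $\mu=0$, and so is orientable.
\end{Theorem}

\begin{proof}
Suppose $\mu\neq0$, and put $\pi=\pi_1L$. By a \emph{cover} we mean a finite connected regular covering $p\colon\tilde L\to L$ with $\tilde L$ orientable, and we write $\tilde\pi=\pi_1\tilde L$. Since $\mu\neq0$, every cover has $b_1\geq1$.

A cover is spin and has even Maslov class. So a spin structure identifies twisted periodic local systems on $\tilde L$ with untwisted ones. For such a local system $E'$,
\begin{equation}\label{eqn:push}
p^*p_*E'=\bigoplus_{g\in\pi/\tilde\pi}g^*E'\otimes\ell_g,
\end{equation}
where $\ell_g$ has rank one, even or odd parity, and holonomy $\pm1$.

Say that $E'$ has \emph{type $\xi$} if its stalk cohomology is non-zero and finite-dimensional, and $\tilde\pi$ acts on it through a character $\xi$ of $H_1(\tilde L)/\mathrm{torsion}$.

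\medskip\noindent\emph{Step 1: a bound on $b_1$.}
Let $E'$ have type $\xi$, and apply Proposition~\ref{prop:one parameter} to $E=p_*E'$. By \eqref{eqn:push}, only the characters $g^*\xi\otimes\ell_g$ occur in the pullback to $\tilde L$ of an object in the thick subcategory generated by $E$. So as $\tau$ ranges over the automorphisms fixing $\bQ(s,\lambda)$, the character ${}^\tau\xi$ takes finitely many values. That is,
\begin{equation}\label{eqn:algebraic}
\xi\text{ is algebraic over }\bQ(s,\lambda).
\end{equation}
Some $f_i$ vanishes at $s$, so $\trdeg\bQ(s)\leq1$. Taking $E'=\xi$ with algebraically independent coordinates gives
\begin{equation}\label{eqn:b1}
b_1(\tilde L)\leq1+\trdeg\bQ(s)\leq2.
\end{equation}

\medskip\noindent\emph{Step 2: the support.}
Let $B$ be the cohomological endomorphism ring, over $\bQ$, of the object of $\Loc(L)$ which corepresents the stalk at a base point. Up to signs in the product, $B$ is the Pontryagin ring $H_*(\Omega L;\bQ)$. The $d$th homology of the component of $g\in\pi$ lies in cohomological degree $\mu(g)-d$. Thus $B$ has a second grading by $d\geq0$, and $B_0$ is the group ring of $\pi$ twisted by signs.

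The ring $R$ acts on the identity functor of $\scrD$, hence on that of the full subcategory $\Loc(L)$. So $s_1$ and $s_2$ define central units in $B$ of cohomological degree zero. The coordinates of a point in the support of $\iota E$ are eigenvalues of these units on the stalk cohomology of $E$.

In a non-negatively graded commutative ring, a unit differs from its degree zero part by a nilpotent element. So $s_1,s_2$ have the same eigenvalues as their components $\bar s_1,\bar s_2\in B_0$, which are again central.

The elements of $\pi$ appearing in $\bar s_1$ or $\bar s_2$ form a finite union of conjugacy classes inside $\ker\mu$. Let $\Delta\subset\ker\mu$ be the subgroup they generate. A finite index subgroup of $\pi$ centralises $\Delta$.

\medskip\noindent\emph{Step 3: for every cover, $\Delta\cap\tilde\pi$ maps to zero in $H_1(\tilde L;\bQ)$.}
Suppose not. After passing to a deeper cover, there are a central element $g\in\tilde\pi$ and a homomorphism $\alpha\colon\tilde\pi\to\bZ$ with $\alpha(g)\neq0$ and $\mu(g)=0$. The subgroup $\langle g\rangle\times\ker\alpha$ has finite index. Let $M$ be the corresponding closed orientable three-manifold.

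The classes $\alpha$ and $\mu$ are independent on $M$, and $M$ is covered by a cover of $L$. So $b_1(M)=2$ by \eqref{eqn:b1}. The group $\pi_1M$ has non-trivial centre, so $M$ is prime. It is not $S^1\times S^2$, so it is aspherical. Hence
\[
H^*(M;\bQ)=H^*(S^1;\bQ)\otimes H^*(\ker\alpha;\bQ).
\]
By Poincar\'e duality, cup product is a non-degenerate skew form on $H^1(\ker\alpha;\bQ)$. This space has dimension one, a contradiction.

\medskip\noindent\emph{Step 4: a two-parameter family.}
Let $E'$ have type $\xi$. By Step 3 and \eqref{eqn:push}, $\Delta\cap\tilde\pi$ acts on the stalk cohomology of $p_*E'$ by diagonal matrices of signs. So $\Delta$ acts through a finite group, and by Step 2 the support of $\iota p_*E'$ is algebraic over $\bQ$. Now \eqref{eqn:b1} gives $b_1=1$ for every cover, and hence for every finite orientable covering of $L$.

Fix a cover $\tilde L$. As $S^2$ is the three-skeleton of $K(\bZ,2)$, there is a map $h\colon\tilde L\to S^2$ for which $\sigma=h^*[S^2]$ is non-zero in $H^2(\tilde L;\bQ)$. By Poincar\'e duality, cup product with $\sigma$ gives isomorphisms $H^0\to H^2$ and $H^1\to H^3$.

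The algebra $C_*(\Omega S^2)$ is free on one odd generator $y$. For $z\in\bC$, let $E_z$ be the periodic local system on $S^2$ with stalk $\bC^{1|1}$ on which $y$ acts by
\[
y_z=\begin{pmatrix}0&z\\1&0\end{pmatrix},\qquad y_z^2=z.
\]
Choose $z$ and the holonomy of $\xi$ algebraically independent, and put $N_z=p_*(\xi\otimes h^*E_z)$.

Apply Proposition~\ref{prop:one parameter} to $N_z$. By \eqref{eqn:algebraic}, $\xi$ is algebraic over $\bQ(\lambda)$, so $z$ is not. Hence there is a $\tau$ which fixes $s$, $\lambda$ and $\xi$, with $z'=\tau z\neq\pm z$. The proposition then implies that $\Hom^*(N_z,N_{z'})\neq0$. We show that in fact this group vanishes.

Deck transformations fix $\xi$, since they fix the non-zero class $\mu$ and $b_1=1$. They send $\sigma$ to $\pm\sigma$. By adjunction and \eqref{eqn:push},
\[
\Hom^*(N_z,N_{z'})=\bigoplus_g\Hom^*_{\tilde L}(g^*h^*E_z\otimes\ell_g,\,h^*E_{z'}).
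\]
The skeletal filtration gives each summand a spectral sequence with second page
\[
H^*(\tilde L;\ell_g)\otimes\End(\bC^{1|1}).
\]
If $\ell_g$ has non-trivial holonomy, this page is zero, because the associated double covering has the same Betti numbers as $\tilde L$.

Otherwise the second differential is given by the first $k$-invariants of the two local systems. It is $\sigma\otimes\delta$, where $\delta(\phi)=y_{z'}\phi\pm(-1)^{|\phi|}\phi\,y_z$. Then $\delta^2=z'-z$, so $\delta$ is invertible and the third page is zero. This contradiction proves the theorem.
\end{proof}

\section{Torsion and the diffeomorphism type}\label{sec:torsion}

By Theorem~\ref{thm:maslov} and Corollary~\ref{cor:graded}, it remains to treat the case where $L$ and $L'=L_{ij}$ are lens spaces with $[L]=\pm[L']$. We work over $\bC$, and choose $q_0,\dots,q_n$ algebraically independent and of modulus one.

\subsection{A generic $B$-field}
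We have $H^2(L;U(1))=0$. So the rank one twisted local systems on $L$ form a torsor under the character group of $\pi_1L$, and they are all unitary. The same holds for $L'$. Write $L_\xi$ for the brane $(L,\xi)$.

\begin{Lemma}\label{lem:affine}
After a shift of the grading on $L$, there are a bijection $\xi\mapsto\xi^\flat$ from rank one twisted local systems on $L$ to those on $L'$, and an isomorphism $\theta\mapsto\theta^\flat$ of character groups, such that
\[
L_\xi\simeq L'_{\xi^\flat}\qquad\text{and}\qquad(\xi\otimes\theta)^\flat=\xi^\flat\otimes\theta^\flat.
\]
\end{Lemma}

\begin{proof}
Any three of the $v_l$ satisfy a linear relation. As the $q_l$ are independent, at most two indices are visible at any point, so each point carries at most one simple module. By Theorem~\ref{thm:bricks}, $L_\xi$ is a shift of the simple module at a point $s(\xi)$. Its homology class shows that $s(\xi)$ lies in $Z=\{f_i=f_j=0\}$. Distinct $\xi$ give orthogonal branes by \eqref{eqn:HF}, so $\xi\mapsto s(\xi)$ is injective.

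This map is equivariant for $G=\operatorname{Aut}(\bC/\overline{\bQ}(q))$. The set $Z$ is a generic fibre of the isogeny of connected tori $s\mapsto(s^{v_i},s^{v_j})$, so $G$ acts transitively on it. Hence $\xi\mapsto s(\xi)$ is a bijection onto $Z$, and the shift does not depend on $\xi$. The same argument applies to $L'$, and we define $\xi^\flat$ by $s(\xi^\flat)=s(\xi)$.

The group $G$ fixes roots of unity, so it acts on both torsors by translations. By transitivity, every translation arises in this way. An equivariant bijection therefore conjugates one group of translations to the other.
\end{proof}

\subsection{Torsion of Floer complexes}
For a finite acyclic complex of Hermitian spaces, let $\tor>0$ be the absolute value of its torsion in unitary bases. It is multiplicative in filtrations with acyclic quotients. It equals $1$ for a based complex which is defined and acyclic over $\bZ$.

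If $A$ and $A'$ are closed unitary rank one branes with $HF^*(A,A')=0$, put $\tor(A,A')=\tor(CF^*(A,A'))$, with the generators orthonormal. The next lemma is a variant of results in \cite{Su,AK}.

\begin{Lemma}\label{lem:invariance}
$\tor(A,A')$ is independent of the Floer data, and so is invariant under exact Lagrangian isotopies.
\end{Lemma}

\begin{proof}
A generic path of Floer data has isolated chords at every time. So it suffices to compare two regular data which are very close to a fixed datum with isolated chords.

Their chords cluster around those of the fixed datum. Filter both complexes by the action values of the fixed datum. The continuation maps in both directions preserve this filtration, as do the homotopies from their composites to the identity. By Gromov compactness, a solution which stays in one filtration level remains close to a single chord of the fixed datum.

Near that chord, the $B$-field and the local systems can be trivialised unitarily. So the associated graded of the cone of the continuation map is defined and acyclic over $\bZ$. Hence the cone has torsion $1$.
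\end{proof}

The following is an analogue, for local systems which need not extend over $W$, of the simple generation by cocores in \cite{Kim}.

\begin{Lemma}\label{lem:ratio}
Let $\phi\colon A\to A'$ be a quasi-isomorphism of closed unitary rank one branes, and let $K$ be a closed graded exact Lagrangian. There is $c>0$ such that
\[
\tor(K_\eta,A')=c\cdot\tor(K_\eta,A)
\]
for every unitary rank one $\eta$ with $HF^*(K_\eta,A)=0$. The same holds with the two arguments of $\tor$ exchanged.
\end{Lemma}

\begin{proof}
Choose a Morse--Smale Weinstein structure, with Liouville flow $\psi^t$. Arrange that $A$, $A'$ and the cocores of the critical handles are transverse, and that the strips and triangles between them are regular. For each such cocore $D$, the complex $CF^*(D,\Cone\phi)$ is acyclic.

Perturb $K$ so that it meets the skeleton transversely, at points $x_1,\dots,x_m$ of the top strata. We may assume that a primitive $\rho$ of the Liouville form on $K$ takes distinct values at these points.

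Let $W_0$ be a large Liouville domain. By the $\lambda$-lemma, for $t\gg0$ the intersection $\psi^t(K)\cap W_0$ consists of $m$ discs, and the $l$th disc converges smoothly to a cocore $D_{(l)}\cap W_0$. On that disc, the primitive is $e^t(\rho(x_l)+o(1))$, and its oscillation tends to zero.

So for large $t$, action filters $CF^*(\psi^tK_\eta,\Cone\phi)$ with one level for each disc. Curves within a level have energy bounded independently of $t$ and $W_0$. If $W_0$ was chosen large enough, the monotonicity lemma keeps them inside $W_0$, so their boundary on $\psi^tK$ stays on one disc. By compactness and regularity, for large $t$ the rigid such curves correspond bijectively to those for $D_{(l)}$.

The local system $\eta$ is unitarily trivial on each disc. Hence the $l$th quotient of the filtration is isometric to a shift of $CF^*(D_{(l)},\Cone\phi)$, and does not depend on $\eta$. So the torsion of $CF^*(\psi^tK_\eta,\Cone\phi)$ does not depend on $\eta$.

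Since $\psi^tK$ is an exact isotopy, Lemma~\ref{lem:invariance} identifies this torsion with $\tor(K_\eta,A')/\tor(K_\eta,A)$. The proof of the last statement is the same.
\end{proof}

\subsection{Identifying the lens space}

\begin{Theorem}\label{thm:diffeo}
$L$ is diffeomorphic to $L'$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:affine}, the two fundamental groups have the same order $d$. We may assume $d>1$.

Let $\theta\neq1$ be a character of $\pi_1L$. For a small Morse perturbation, $CF^*(L_\eta,L_{\eta\otimes\theta})$ is the Morse complex of $L$ with coefficients in $\theta$. So its torsion is the Reidemeister torsion, which with a suitable convention is
\[
\tor_L(\theta)=|1-\theta(g)|\,|1-\theta(g')|.
\]
Here $g,g'$ are the generators of $\pi_1L$ given by the cores of a genus one Heegaard splitting. In particular $\prod_{\theta\neq1}\tor_L(\theta)=d^2$. The same holds for $L'$.

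Apply Lemma~\ref{lem:ratio} once in each argument, to the quasi-isomorphisms of Lemma~\ref{lem:affine}. This gives positive functions $c_1$ and $c_2$ such that, for all $\eta\neq\xi$,
\[
\tor(L'_{\eta^\flat},L'_{\xi^\flat})=c_1(\eta)\,\tor(L_\eta,L'_{\xi^\flat})=c_1(\eta)\,c_2(\xi)\,\tor(L_\eta,L_\xi).
\]
Put $\xi=\eta\otimes\theta$ and multiply over all $\eta$. Then
\[
\bigl(\tor_{L'}(\theta^\flat)/\tor_L(\theta)\bigr)^d=\prod_\eta c_1(\eta)\prod_\xi c_2(\xi),
\]
so the ratio $\tor_{L'}(\theta^\flat)/\tor_L(\theta)$ is independent of $\theta\neq1$. Its product over all $\theta\neq1$ is $d^2/d^2$, so the ratio is $1$.

We have found an isomorphism of fundamental groups which matches the absolute values of the torsions at all non-trivial characters. By the theorem of Reidemeister and Franz \cite[\S12]{Mi}, two lens spaces with this property are diffeomorphic.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

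\end{document}
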